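\documentclass[letterpaper]{article}

\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb,array,url}

\newcommand{\bbF}{\mathbb F}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\title{Improved Lower Bounds on the Extremal Numbers of\\ Even Cycles and Their Hypergraph Suspensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all fixed $r\ge 2$ and $k\ge 2$, we construct $r$-uniform hypergraphs with $n$ vertices and $\Omega(n^{r-1+3/(4k)})$ edges in which no set of $r-2$ vertices has a cycle $C_{2k}$ in its link.
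For $r\ge 3$, the best general exponent known before was $r-1+1/(2k-1)$.
The result is also new for graphs. We show that $\ex(n,C_{2k})=\Omega(n^{1+1/d})$, where $d=\lfloor 4k/3\rfloor$ for even $k$ and $d=\lfloor 4k/3\rfloor-1$ for odd $k$.
This improves the exponent of Lazebnik, Ustimenko and Woldar for every $k\ge 8$.
\end{abstract}

\begin{center}{\small\textbf{Keywords:} Tur\'an problem, even cycles, hypergraph suspension, matrix groups, Sidon sets.}\end{center}

\section{Introduction}

We refer to $r$-uniform hypergraphs as $r$-graphs.
Given an $r$-graph $F$, the extremal number $\ex_r(n,F)$ is the maximum number of edges in an $n$-vertex $r$-graph that is \emph{$F$-free}, that is, has no subgraph isomorphic to $F$.
We omit the subscript when $r=2$.

For the cycle of length $2k$, Bondy and Simonovits \cite{BS} proved that $\ex(n,C_{2k})=O(n^{1+1/k})$.
Matching constructions are known for $k\in\{2,3,5\}$; see \cite{Benson,Wenger}.
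The best lower bound for general $k$ dates from 1995. By passing to connected components of the graphs $\D(k,q)$ of \cite{LU}, Lazebnik, Ustimenko and Woldar \cite{LUW} showed that
\begin{equation}
\label{eq:LUW}
\ex(n,C_{2k})=\Omega\left(n^{1+\frac1{\lfloor 3k/2\rfloor-1}}\right).
\end{equation}
To our knowledge, the only case other than $k=5$ in which a larger exponent has been obtained is $k=7$. There Terlep and Williford \cite{TW} used Lie algebras related to generalized Kac--Moody algebras to prove $\ex(n,C_{14})=\Omega(n^{9/8})$.
These constructions are surveyed in \cite{LW}.

In this paper we give one construction for all cycle lengths and all uniformities.
Its density is governed by the quantity
\begin{equation}
\label{eq:dk}
d(k)=\begin{cases}\lfloor 4k/3\rfloor-1&\text{if $k$ is odd,}\\ \lfloor 4k/3\rfloor&\text{if $k$ is even.}\end{cases}
\end{equation}
We describe the results for hypergraphs first, and then those for graphs.

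\subsection{Hypergraphs}

Let $H$ be an $r$-graph and $T$ a set of $r-2$ vertices.
The \emph{link} $L_{T,H}$ is the graph formed by the pairs $uv$ for which $T\cup\{u,v\}$ is an edge of $H$; we discard isolated vertices.
The \emph{suspension} $\widetilde C^{(r)}_{2k}$ is the $r$-graph obtained by adding the same $r-2$ new vertices to each edge of $C_{2k}$.
Thus $\widetilde C^{(2)}_{2k}=C_{2k}$, and $H$ is $\widetilde C^{(r)}_{2k}$-free exactly when all of its links are $C_{2k}$-free.
Applying the Bondy--Simonovits theorem in each link gives
\begin{equation}
\label{eq:upper}
\ex_r(n,\widetilde C^{(r)}_{2k})=O(n^{r-1+1/k}).
\end{equation}

Mubayi \cite{Mubayi} showed that (\ref{eq:upper}) is tight for $k=2$.
Mukherjee \cite{Mukherjee} extended the graphs $\D(k,q)$ to $3$-graphs in characteristic $3$, and proved that
\[
\ex_3(n,\widetilde C^{(3)}_6)=\Theta(n^{7/3})\quad\text{and}\quad \ex_3(n,\widetilde C^{(3)}_8)=\Omega(n^{11/5}).
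\]
Recently, Liu \cite{Liu} lifted Wenger's graphs to every uniformity, and so proved that (\ref{eq:upper}) is tight for all $r$ when $k\in\{3,5\}$.
In the remaining cases with $r\ge3$, the best known lower bound is the probabilistic one \cite{Liu,Mukherjee}:
\begin{equation}
\label{eq:random}
\ex_r(n,\widetilde C^{(r)}_{2k})=\Omega\left(n^{r-1+\frac1{2k-1}}\right).
\end{equation}
Our main theorem replaces $2k-1$ by $d(k)$.

\begin{thm}
\label{thm:main}
Let $r,k\ge 2$, let $q$ be a power of $2$, and put $d=d(k)$. There is an $r$-partite $r$-graph $H$ such that
\begin{enumerate}
\item $H$ has $rq^{d}$ vertices and $q^{(r-1)d+1}$ edges,
\item all nonempty links of $H$ are isomorphic to one $q$-regular bipartite graph on $2q^d$ vertices, and
\item $H$ is $\widetilde C^{(r)}_{2k}$-free.
\end{enumerate}
\end{thm}

Given a large $n$, take the largest power $q$ of $2$ with $rq^{d}\le n$ and add isolated vertices. Since $q>\frac12(n/r)^{1/d}$, we obtain the following.

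\begin{cor}
\label{cor:hyper}
For all fixed $r,k\ge 2$,
\[
\ex_r(n,\widetilde C^{(r)}_{2k})=\Omega\left(n^{r-1+\frac1{d(k)}}\right),\quad\text{and in particular}\quad \ex_r(n,\widetilde C^{(r)}_{2k})=\Omega\left(n^{r-1+\frac3{4k}}\right).
\]
\end{cor}

As $d(2)=2$, $d(3)=3$ and $d(4)=d(5)=5$, Corollary~\ref{cor:hyper} recovers the exponents of Mubayi, Mukherjee and Liu.
For every other pair $(r,k)$ with $r\ge 3$, it improves the known exponent.

The construction can also exclude several cycle lengths at once.

\begin{thm}
\label{thm:lengths}
Let $r,k\ge 2$, let $q$ be a power of $2$, and let $\Lambda\subseteq\{2,\ldots,k\}$. Let $e$ be the number of even $\ell\in\Lambda$ with $\ell>2k/3$, and put $d=\lfloor 4k/3\rfloor-1+e$.
There is an $r$-partite $r$-graph which has properties 1 and 2 of Theorem~\ref{thm:main} for this $d$, and which is $\widetilde C^{(r)}_{2\ell}$-free for every $\ell\in\Lambda$.
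\end{thm}

For $\Lambda=\{2,\ldots,k\}$ we have $d=\lfloor 3k/2\rfloor-1$.
So in every uniformity, all nonempty links can have girth at least $2k+2$ while being as dense as the graphs in (\ref{eq:LUW}).
Mukherjee \cite{Mukherjee} proposed to obtain links of large girth for $r=3$ by studying certain graphs $\D'(k,q)$; our proof does not use these graphs.

\subsection{Graphs}

The case $r=2$ of Corollary~\ref{cor:hyper} is a bound for the classical even cycle problem.

\begin{cor}
\label{cor:graph}
For every fixed $k\ge 2$, we have $\ex(n,C_{2k})=\Omega(n^{1+1/d(k)})$. In particular, $\ex(n,C_{2k})=\Omega(n^{1+3/(4k)})$.
\end{cor}

This matches the best known exponent for each $k\le 7$, including the exceptional values $k=5$ and $k=7$.
For every $k\ge 8$ we have $d(k)<\lfloor 3k/2\rfloor-1$, so the bound is larger than (\ref{eq:LUW}) by a power of $n$.
For instance, $\ex(n,C_{16})=\Omega(n^{11/10})$ and $\ex(n,C_{22})=\Omega(n^{14/13})$.
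Table~\ref{table:compare} compares the bounds.
The gain comes from allowing some shorter cycles, and we do not improve on \cite{LUW} for graphs of given girth.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|l||c|c|c|c|c|c|c|c|c|c|c|}
\hline
$k$ & 3&4&5&6&7&8&9&10&11&12& large $k$\\ \hline\hline
Previous, $r\ge4$ & 3&7&5&11&13&15&17&19&21&23& $2k-1$\\ \hline
Previous, $r=3$ & 3&5&5&11&13&15&17&19&21&23& $2k-1$\\ \hline
Previous, $r=2$ & 3&5&5&8&8&11&12&14&15&17& $3k/2+O(1)$\\ \hline
This paper, all $r\ge2$ & 3&5&5&8&8&10&11&13&13&16& $4k/3+O(1)$\\ \hline
\end{tabular}
\caption{Values of $d$ in the lower bound $\ex_r(n,\widetilde C^{(r)}_{2k})=\Omega(n^{r-1+1/d})$.}
\label{table:compare}
\end{table}

The proof of Theorem~\ref{thm:main} needs characteristic $2$.
When $k$ is odd, a different group gives the same exponent in every odd characteristic, and hence a better constant for general $n$.

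\begin{thm}
\label{thm:odd}
If $k\ge 3$ is odd, then the conclusion of Theorem~\ref{thm:main} holds for every prime power $q$. Consequently, for fixed $r\ge2$ and $n\to\infty$,
\[
\ex_r(n,\widetilde C^{(r)}_{2k})\ge(1-o(1))\left(\frac nr\right)^{r-1+1/d(k)}.
\]
In particular, $\ex(n,C_{2k})\ge (1-o(1))(n/2)^{1+1/d(k)}$.
\end{thm}

\begin{rmk}
Several ingredients of the proofs are known.
The use of congruence quotients of matrix groups to avoid short cycles goes back to Margulis \cite{Margulis}, and the fact that a matrix in $\SL_2$ congruent to $I$ modulo $M$ has trace $2$ modulo $M^2$ is the principle behind the girth bound of Lubotzky, Phillips and Sarnak \cite{LPS}.
Our two groups correspond to the two affine Lie algebras with $2\times2$ Cartan matrices, and the idea of building dense graphs from such algebras is that of \cite{LU,TW}.
The passage from nonabelian Sidon-type sets to $C_{2k}$-free graphs is described in \cite{OS,BT}.
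The new point in Theorem~\ref{thm:main} is that a cycle of length exactly $2k$ is detected by a single coefficient of a trace, and that in characteristic $2$ this coefficient vanishes on a normal subgroup which, for large $k$, is much bigger than the usual congruence subgroup.
\end{rmk}

In Section~2 we reduce the problem to finding certain subsets of groups, construct the groups, and prove Theorems~\ref{thm:main} and~\ref{thm:lengths}.
Section~3 contains the proof of Theorem~\ref{thm:odd}.

\section{Lower bounds on $\ex_r(n,\widetilde C^{(r)}_{2k})$}

We begin by showing that one subset of a finite group yields hypergraphs of all uniformities. The following terminology is taken from \cite{BT}.

\begin{defn}[$S'_\ell$-sets]
Let $\ell\ge2$. A subset $S$ of a group $\Gamma$ is an \emph{$S'_\ell$-set} if
\[
\sigma_1\tau_1^{-1}\sigma_2\tau_2^{-1}\cdots\sigma_\ell\tau_\ell^{-1}\ne 1
\]
whenever $\sigma_i,\tau_i\in S$ satisfy $\sigma_i\ne\tau_i$ and $\tau_i\neq\sigma_{i+1}$ for all $i$, with indices modulo $\ell$.
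\end{defn}

\begin{defn}[The $r$-graphs $H_r(\Gamma,S)$]
Let $S$ be a subset of a finite group $\Gamma$, and let $V_1,\ldots,V_r$ be disjoint copies of $\Gamma$.
The $r$-partite $r$-graph $H_r(\Gamma,S)$ has parts $V_1,\ldots,V_r$, and vertices $g_1\in V_1,\ldots,g_r\in V_r$ form an edge if and only if $g_1g_2\cdots g_r\in S$.
\end{defn}

\begin{prop}
\label{prop:lift}
The $r$-graph $H_r(\Gamma,S)$ has $r|\Gamma|$ vertices and $|\Gamma|^{r-1}|S|$ edges, and each of its nonempty links is isomorphic to the $|S|$-regular bipartite graph $H_2(\Gamma,S)$.
If $S$ is an $S'_\ell$-set, then $H_r(\Gamma,S)$ is $\widetilde C^{(r)}_{2\ell}$-free.
\end{prop}

\begin{proof}
Once $r-1$ of the factors $g_i$ are fixed, exactly $|S|$ values of the remaining factor give an edge. This proves the edge count, and the regularity of $H_2(\Gamma,S)$.

If the link of $T$ is nonempty, then $T$ has one vertex in each part other than some two parts $V_i$ and $V_j$, where $i<j$.
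There are then $c_1,c_2,c_3\in\Gamma$, depending only on $T$, such that $g\in V_i$ and $h\in V_j$ are adjacent in the link if and only if $c_1gc_2hc_3\in S$.
The bijections $g\mapsto c_1gc_2$ and $h\mapsto hc_3$ carry the link onto $H_2(\Gamma,S)$.

Finally, suppose that $g_1,h_1,\ldots,g_\ell,h_\ell$ are the consecutive vertices of a cycle in $H_2(\Gamma,S)$, with $g_i\in V_1$ and $h_i\in V_2$.
Put $\sigma_i=g_ih_i$ and $\tau_i=g_{i+1}h_i$, which lie in $S$.
We have $\sigma_i\ne\tau_i$ because $g_i\ne g_{i+1}$, and $\tau_i\ne\sigma_{i+1}$ because $h_i\ne h_{i+1}$.
Since $\sigma_i\tau_i^{-1}=g_ig_{i+1}^{-1}$, the product $\sigma_1\tau_1^{-1}\cdots\sigma_\ell\tau_\ell^{-1}$ equals $1$. Hence $S$ is not an $S'_\ell$-set.
\end{proof}

Both of our $S'_\ell$-sets will be built from two one-parameter subgroups, by way of the next observation.

\begin{lemma}
\label{lem:word}
Let $x$ and $y$ be homomorphisms from $(\bbF_q,+)$ to a group, and put $s(a)=x(a)y(a)$.
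Let $a_i,b_i\in\bbF_q$ satisfy $a_i\ne b_i$ and $b_i\ne a_{i+1}$ for all $i$ modulo $\ell$. Then
\begin{equation}
\label{eq:word}
w=s(a_1)s(b_1)^{-1}\cdots s(a_\ell)s(b_\ell)^{-1}
\end{equation}
is conjugate to a product $x(\lambda_1)y(\mu_1)\cdots x(\lambda_\ell)y(\mu_\ell)$ in which all $\lambda_i$ and $\mu_i$ are nonzero.
\end{lemma}

\begin{proof}
We have $s(a)s(b)^{-1}=x(a)y(a-b)x(-b)$. Therefore $x(-b_\ell)\,w\,x(b_\ell)$ is such a product, with $\lambda_i=a_i-b_{i-1}$ and $\mu_i=a_i-b_i$.
\end{proof}

\subsection{The groups $P$ and $N$}

For the rest of this section, let $k$, $q$, $\Lambda$ and $e$ be as in Theorem~\ref{thm:lengths}; in particular, $\bbF_q$ has characteristic $2$.
We work over the ring
\[
R=\bbF_q[t]/(t^{k+1}),
\]
and write $[t^i]f$ for the coefficient of $t^i$ in $f\in R$, where $0\le i\le k$.
Put $m=\lfloor k/3\rfloor$, and define two ideals and one $\bbF_q$-subspace of $R$ by
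\[
\fb=t^{\lceil k/2\rceil}R,\qquad \fc=t^{\lfloor k/2\rfloor+1}R,\qquad
W=\left\{u\in t^{m+1}R:\ [t^{\ell/2}]u=0\text{ for all even }\ell\in\Lambda\right\}.
\]
The exponents defining $\fb$ and $\fc$ add up to $k+1$. As $k\ge2$, we have
\begin{equation}
\label{eq:ideals}
\fb\fc=0,\qquad t\fb\subseteq\fc\subseteq\fb\subseteq tR,\qquad \fc\subseteq t^2R.
\end{equation}
The conditions defining $W$ involve only coefficients of index at most $k/2$. Moreover, $2(m+1)>k/2$ and $3(m+1)\ge k+1$. These three facts give, respectively,
\begin{equation}
\label{eq:W}
\fc\subseteq W,\qquad uu'\in\fc,\qquad u^3=0\qquad\text{for all }u,u'\in W.
\end{equation}

\begin{defn}[The groups $P$ and $N$]
Let
\begin{align*}
P&=\left\{\begin{bmatrix}\alpha&\beta\\\gamma&\delta\end{bmatrix}\in\SL_2(R):\ \alpha\in1+tR,\ \ \gamma\in tR,\ \ [t^0]\beta=[t^1]\gamma\right\},\\
N&=\left\{\begin{bmatrix}\alpha&\beta\\\gamma&\delta\end{bmatrix}\in\SL_2(R):\ \alpha\in1+W,\ \ \beta\in\fb,\ \ \gamma\in\fc\right\}.
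\end{align*}
\end{defn}

The next two propositions contain all that we need to know about $P$ and $N$.

\begin{prop}
\label{prop:trace}
If $g\in N$, then $\tr g=u^2$ for some $u\in W$. In particular, $[t^\ell]\tr g=0$ for every $\ell\in\Lambda$.
\end{prop}

\begin{prop}
\label{prop:normal}
The set $P$ is a group, and $N$ is a normal subgroup of $P$ of index $q^{k-1+m+e}$.
\end{prop}

\subsubsection{Proof of Proposition~\ref{prop:trace}}

Let $g\in N$ have entries $\alpha,\beta,\gamma,\delta$, and write $\alpha=1+u$ with $u\in W$.
By (\ref{eq:ideals}) we have $\beta\gamma=0$, so $\delta=\alpha^{-1}$.
Since $u^3=0$ and the characteristic is $2$, this means $\delta=1+u+u^2$. Writing $u=\sum_i u_it^i$, we obtain
\[
\tr g=(1+u)+(1+u+u^2)=u^2=\sum_i u_i^2t^{2i}.
\]
If $\ell$ is odd, the coefficient of $t^\ell$ is therefore zero. If $\ell\in\Lambda$ is even, the coefficient is $u_{\ell/2}^2$, which is zero by the definition of $W$. \hfill$\Box$

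\subsubsection{Proof of Proposition~\ref{prop:normal}}

A nonempty subset of a finite group is a subgroup as soon as it is closed under multiplication. Consider the product
\[
\begin{bmatrix}\alpha&\beta\\\gamma&\delta\end{bmatrix}
\begin{bmatrix}\alpha'&\beta'\\\gamma'&\delta'\end{bmatrix}
=\begin{bmatrix}\alpha\alpha'+\beta\gamma'&\alpha\beta'+\beta\delta'\\ \gamma\alpha'+\delta\gamma'&\gamma\beta'+\delta\delta'\end{bmatrix}.
\]
The matrices in $\SL_2(R)$ with $\alpha\in 1+tR$ and $\gamma\in tR$ are those which are upper unitriangular modulo $t$, so they form a group.
The formula shows that $[t^0]\beta$ and $[t^1]\gamma$ are homomorphisms from this group to $(\bbF_q,+)$.
The set $P$ on which they agree is thus a subgroup.
We have $N\subseteq P$ because $W,\fb\subseteq tR$ and $\fc\subseteq t^2R$.

If both factors lie in $N$, then the upper right and lower left entries of the product lie in $\fb$ and $\fc$, respectively.
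With $\alpha=1+u$ and $\alpha'=1+u'$, the upper left entry is $1+(u+u'+uu')$, since $\beta\gamma'=0$. This lies in $1+W$ by (\ref{eq:W}). So $N$ is a subgroup.

Next we prove normality. Every element of $P$ factors as
\[
\begin{bmatrix}\alpha&\beta\\\gamma&\delta\end{bmatrix}=
\begin{bmatrix}1&0\\\gamma\alpha^{-1}&1\end{bmatrix}
\begin{bmatrix}\alpha&0\\0&\alpha^{-1}\end{bmatrix}
\begin{bmatrix}1&\beta\alpha^{-1}\\0&1\end{bmatrix},
\qquad \gamma\alpha^{-1}\in tR,
\]
so it is enough to show that conjugation by each of these three kinds of matrices maps $N$ into $N$.
Now let $g\in N$ have entries $\alpha,\beta,\gamma,\delta$. By Proposition~\ref{prop:trace} and (\ref{eq:W}), we have $\tr g\in\fc$.
\begin{itemize}
\item Conjugation by a diagonal matrix fixes $\alpha$ and multiplies $\beta$ and $\gamma$ by units. The result lies in $N$.

\item In characteristic $2$, a $2\times 2$ unitriangular matrix is its own inverse. For $z\in R$,
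\[
\begin{bmatrix}1&z\\0&1\end{bmatrix}g\begin{bmatrix}1&z\\0&1\end{bmatrix}
=\begin{bmatrix}\alpha+z\gamma&\beta+z\tr g+z^2\gamma\\ \gamma&\delta+z\gamma\end{bmatrix}.
\]
Each entry has changed by an element of $\fc$. Since $\fc\subseteq W$ and $\fc\subseteq\fb$, the result lies in $N$.

\item For $z\in tR$,
\[
\begin{bmatrix}1&0\\z&1\end{bmatrix}g\begin{bmatrix}1&0\\z&1\end{bmatrix}
=\begin{bmatrix}\alpha+z\beta&\beta\\ \gamma+z\tr g+z^2\beta&\delta+z\beta\end{bmatrix}.
\]
Here $z\beta\in t\fb\subseteq\fc$. Again each entry has changed by an element of $\fc$, and the result lies in $N$.
\end{itemize}

It remains to compute the index.
In both groups $\alpha$ is a unit, so every permitted choice of $\alpha,\beta,\gamma$ determines exactly one $\delta$.
Choosing $\alpha$, $\beta$ and $\gamma$ in this order gives
\[
|P|=q^k\cdot q^{k+1}\cdot q^{k-1}=q^{3k}.
\]
The space $t^{m+1}R$ has dimension $k-m$. The condition $[t^{\ell/2}]u=0$ is nontrivial on it exactly when $\ell/2\ge m+1$, that is, when $\ell>2k/3$.
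Hence $|W|=q^{k-m-e}$. Also $|\fb||\fc|=q^{k+1}$, and so $|N|=q^{2k+1-m-e}$.
The index of $N$ is $q^{k-1+m+e}$, as claimed. \hfill$\Box$

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:lengths}}

\begin{proof}[Proof of Theorem~\ref{thm:lengths}]
Let $\Gamma=P/N$. Since $k+m=\lfloor 4k/3\rfloor$, Proposition~\ref{prop:normal} gives $|\Gamma|=q^d$.
For $a\in\bbF_q$, define elements of $\SL_2(R)$ by
\[
x(a)=\begin{bmatrix}1&a\\0&1\end{bmatrix},\qquad
y(a)=\begin{bmatrix}1&0\\at&1\end{bmatrix},\qquad
s(a)=x(a)y(a)=\begin{bmatrix}1+a^2t&a\\at&1\end{bmatrix}.
\]
Then $s(a)\in P$, and we let $S=\{s(a)N:a\in\bbF_q\}\subseteq\Gamma$.
The homomorphism $[t^0]\beta$ vanishes on $N$ and takes the value $a$ at $s(a)$. Hence $|S|=q$.
By Proposition~\ref{prop:lift}, the $r$-graph $H_r(\Gamma,S)$ has all the required properties, provided that $S$ is an $S'_\ell$-set for every $\ell\in\Lambda$.

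Suppose that this fails for some $\ell\in\Lambda$. Then $N$ contains a matrix $w$ as in (\ref{eq:word}).
By Lemma~\ref{lem:word}, $w$ has the same trace as a product $x(\lambda_1)y(\mu_1)\cdots x(\lambda_\ell)y(\mu_\ell)$ with all $\lambda_i,\mu_i\ne0$. Now
\[
x(\lambda)y(\mu)=\begin{bmatrix}1&\lambda\\0&1\end{bmatrix}+t\begin{bmatrix}\lambda\mu&0\\\mu&0\end{bmatrix}.
\]
In a product of $\ell$ such factors, the only way to obtain $t^\ell$ is to take the second summand each time. As $\ell\le k$, it follows that
\begin{equation}
\label{eq:top}
[t^\ell]\tr w=\tr\left(\begin{bmatrix}\lambda_1\mu_1&0\\\mu_1&0\end{bmatrix}\cdots\begin{bmatrix}\lambda_\ell\mu_\ell&0\\\mu_\ell&0\end{bmatrix}\right)=\prod_{i=1}^\ell\lambda_i\mu_i\ne0.
\end{equation}
This contradicts Proposition~\ref{prop:trace}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:lengths} with $\Lambda=\{k\}$. Then $e=0$ for odd $k$ and $e=1$ for even $k$, so $d=d(k)$.
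\end{proof}

\begin{rmk}
The saving over (\ref{eq:LUW}) can be read off from Proposition~\ref{prop:trace}.
To make all of $u^2$ vanish, one has to set about $k/2$ coefficients of $u$ to zero.
To make only $[t^k]\tr g$ vanish, it is enough in characteristic $2$ to have $u^3=0$, which costs about $k/3$ coefficients, and to impose at most one further condition.
The coefficients of the traces of alternating products also appear, as explicit polynomials, in the recent paper \cite{ZMCTJ}. There they are used to exhibit shortest cycles in $\D(k,q)$ for even $q$.
\end{rmk}

Our bound meets (\ref{eq:upper}) only for $k\in\{2,3,5\}$.
For even $k$, the single condition $[t^{k/2}]u=0$ costs a factor $q$ in the number of vertices, and we do not know how to avoid it.
The case $k=4$ of the following question asks for the order of magnitude of $\ex(n,C_8)$.

\begin{prob}
Is $\ex(n,C_{2k})=\Omega\big(n^{1+1/(\lfloor4k/3\rfloor-1)}\big)$ also for even $k\ge4$?
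\end{prob}

\section{A construction in odd characteristic}

In this section $k\ge3$ is odd, $q$ is an odd prime power, and again $R=\bbF_q[t]/(t^{k+1})$.
We replace $\SL_2$ by a unitary group of $3\times3$ matrices, and the trace of $g$ by $\det(g-I)$.

Let $E_{ij}$ denote the $3\times 3$ matrix units, and put $E=E_{12}+E_{23}$ and $F=E_{31}$.
For an integer $h$, let $M_h$ be the $\bbF_q$-span of the three matrices $E_{ij}$ with $j-i\equiv h\pmod 3$. Then $M_hM_{h'}\subseteq M_{h+h'}$ and $E,F\in M_1$.
Let $A\mapsto A^*$ be reflection in the antidiagonal, so that $E_{ij}^*=E_{4-j,4-i}$. This map reverses products and fixes $E$ and $F$.
We write a matrix over $R$ as $g=\sum_{h=0}^kg_ht^h$, where each $g_h$ has entries in $\bbF_q$, and we set $g^\dagger=\sum_{h=0}^k g_h^*(-t)^h$. The map $g\mapsto g^\dagger$ also reverses products.

\begin{defn}[The groups $Q$ and $Z$]
Let $Q$ be the set of all $g\in\SL_3(R)$ such that
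\[
g_0=I,\qquad g_1\in\bbF_q(E+F),\qquad g_h\in M_h\ \text{ for all }h,\qquad g^\dagger g=I.
\]
Let $Z=\{I+ct^kK:c\in\bbF_q\}$, where $K=0$, $E_{31}$ or $E_{13}$ according as $k\equiv 0$, $1$ or $2\pmod 3$.
\end{defn}

The set $Q$ is closed under multiplication, so it is a group.
Since $k\ge3$ is odd, $K\in M_k$, $K^*=K$ and $\tr K=0$, the group $Z$ is contained in $Q$.
It is central, because every element of $Q$ is congruent to $I$ modulo $t$ and $t^{k+1}=0$.

\begin{prop}
\label{prop:unitary}
The order of $Q/Z$ divides $q^{d(k)}$.
\end{prop}

\subsection{Proof of Proposition~\ref{prop:unitary}}

Let $Q_h=\{g\in Q:g\equiv I\pmod{t^h}\}$, so that $Q_1=Q$ and $Q_{k+1}=\{I\}$.
For $1\le h\le k$, the map $g\mapsto g_h$ is a homomorphism from $Q_h$ to $(M_h,+)$ with kernel $Q_{h+1}$.
Comparing coefficients of $t^h$ in $\det g=1$ and $g^\dagger g=I$ shows that its image lies in the space
\[
U_h=\{A\in M_h:\ \tr A=0,\ A^*=(-1)^{h+1}A\}.
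\]
If $3\nmid h$, then $*$ exchanges two of the matrix units spanning $M_h$ and fixes the third. So $U_h$ has dimension $2$ for odd $h$ and dimension $1$ for even $h$.
If $3\mid h$, then $U_h$ is spanned by $\diag(1,-2,1)$ for odd $h$ and by $\diag(1,0,-1)$ for even $h$.
Thus $\dim U_h=2$ if $h$ is coprime to $6$, and $\dim U_h=1$ otherwise.

For $h=1$, the image lies in $\bbF_q(E+F)$ by definition, so $|Q_1/Q_2|$ divides $q$.
The order of $Q_k/Z$ also divides $q$, because $|Z|=q$ when $k$ is coprime to $6$.
Therefore $|Q/Z|$ divides $q^{k+\nu}$, where $\nu$ counts the integers $h$ with $1<h<k$ that are coprime to $6$.
For $k=6j+1$, $6j+3$ and $6j+5$, we have $\nu=2j-1$, $2j$ and $2j$, respectively.
In each case $\nu=\lfloor k/3\rfloor-1$, and hence $k+\nu=d(k)$. \hfill$\Box$

\subsection{Proof of Theorem~\ref{thm:odd}}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
By Theorem~\ref{thm:main}, we need only treat odd $q$.
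Since $E^2=E_{13}$ and $E^3=F^2=0$, the formulas
\[
x(a)=I+atE+\tfrac12a^2t^2E^2,\qquad y(a)=I+atF
\]
define homomorphisms from $(\bbF_q,+)$ to $\SL_3(\bbF_q[t])$. Put $s(a)=x(a)y(a)$.
Modulo $t^{k+1}$ we have $x(a)^\dagger=x(-a)$ and $y(a)^\dagger=y(-a)$.
The coefficient of $t^h$ in $s(a)$ lies in $M_h$, and it equals $a(E+F)$ for $h=1$.
Hence the matrices $s(a)$ reduce to elements of $Q$ which are distinct modulo $Z$.
Let $S\subseteq Q/Z$ be the set of their $q$ images. We claim that $S$ is an $S'_k$-set.

If not, there is a matrix $w\in\SL_3(\bbF_q[t])$ as in (\ref{eq:word}), with $\ell=k$, whose reduction lies in $Z$.
We compute the coefficient of $t^{3k}$ in the polynomial $\det(w-I)\in\bbF_q[t]$ in two ways.
First, $w-I=t^kA(t)$ for a polynomial matrix $A(t)$ whose constant term is a multiple of the singular matrix $K$. Thus
\begin{equation}
\label{eq:detzero}
[t^{3k}]\det(w-I)=\det A(0)=0.
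\end{equation}
Second, as $\det w=1$, the characteristic polynomial of $w$ is $z^3-(\tr w)z^2+(\tr w^{-1})z-1$. Setting $z=1$ gives
\[
\det(w-I)=\tr w-\tr w^{-1}.
\]
By Lemma~\ref{lem:word}, $w$ is conjugate to $x(\lambda_1)y(\mu_1)\cdots x(\lambda_k)y(\mu_k)$ with all $\lambda_i,\mu_i\ne0$.
The matrix $x(\lambda)y(\mu)$ and its inverse $y(-\mu)x(-\lambda)$ have degree at most $3$ in $t$, and their coefficients of $t^3$ are $\frac12\lambda^2\mu E_{11}$ and $-\frac12\lambda^2\mu E_{33}$, respectively. Since $k$ and $q$ are odd,
\[
[t^{3k}]\det(w-I)=\left(1-(-1)^k\right)\prod_{i=1}^k\frac{\lambda_i^2\mu_i}2\ne0.
\]
This contradicts (\ref{eq:detzero}), and the claim follows.

By Proposition~\ref{prop:unitary}, the direct product of $Q/Z$ with a suitable cyclic group is a group $\Gamma$ of order exactly $q^{d(k)}$, in which $S$ is still an $S'_k$-set.
Proposition~\ref{prop:lift} shows that $H_r(\Gamma,S)$ has the three properties in Theorem~\ref{thm:main}.

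Finally, given a large $n$, let $q$ be the largest prime with $rq^{d(k)}\le n$.
The prime number theorem gives $q=(1-o(1))(n/r)^{1/d(k)}$, so the $r$-graph has $q^{(r-1)d(k)+1}=(1-o(1))(n/r)^{r-1+1/d(k)}$ edges.
\end{proof}

\end{document}
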